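\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\tr}{\mathrm{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Odd primary homology of cobordism categories]{Odd primary homology of the oriented cobordism category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ and every $d$ we calculate the mod $p$ homology of the classifying space of the cobordism category of oriented $d$-manifolds. We do the same for $\Omega^\infty MTSO(2r)$ and $\Omega^\infty MTU(r)$ for all $r$. This determines the stable mod $p$ homology of the diffeomorphism groups of simply connected $4$-manifolds and of $\#^gS^3\times S^3$.
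\end{abstract}

\maketitle

\section{Introduction}

Let $\CC_d$ be the cobordism category of oriented $d$-manifolds. Let $MTSO(d)$ and $MTU(r)$ be the Thom spectra of the negatives of the universal bundles over $BSO(d)$ and $BU(r)$. By \cite{GMTW} there is an equivalence $B\CC_d\simeq\Omega^\infty\Sigma MTSO(d)$, and there are cofibre sequences
\begin{equation}\label{eq:gmtw}
\begin{gathered}
\Sigma^{-1}MTSO(d-1)\to MTSO(d)\to\Sigma^\infty BSO(d)_+,\\
\Sigma^{-2}MTU(r-1)\to MTU(r)\to\Sigma^\infty BU(r)_+.
\end{gathered}
\end{equation}
The colimits along the first maps are $MSO$ and $MU$.

\subsection{Moduli spaces and earlier calculations}

In even dimensions these spectra govern the stable homology of diffeomorphism groups. Galatius and Randal-Williams \cite{GRW1,GRW2,GRW3} proved that $B\Diff(\#^gS^3\times S^3,D^6)$ has the homology of $\Omega^\infty_0MTSpin(6)$ in degrees at most $(g-3)/2$. For a closed simply connected $4$-manifold $W$, they proved that the limit over $g$ of $B\Diff(W\#(\#^gS^2\times S^2),D^4)$ has the homology of $\Omega_0^\infty MTSO(4)$ or $\Omega_0^\infty MTSpin(4)$. At odd primes $MTSpin(d)\simeq MTSO(d)$.

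The rational homology of these infinite loop spaces follows from the Thom isomorphism. Mod $p$ homology is harder, because the spectra have cells of negative dimension. Galatius \cite{G} calculated it for $MTSO(2)=MTU(1)$, and Randal-Williams \cite{RW} treated the unoriented analogues in dimensions $1$ and $2$. Kashiwabara and Zare \cite{KZ1,KZ2} split off known summands in higher dimensions, and showed that the short exact sequences found in low dimensions do not persist. They record that, degenerate cases aside, Galatius' calculation is the only one known at odd primes.

In this paper we treat all dimensions at all odd primes. Two cases are not covered: the prime $2$, and the loop space $\Omega B\CC_d$ for odd $d$.

\subsection{Outline and statement of results}

From now on $p$ is an odd prime, spectra are localised at $p$, and homology has coefficients in $\F_p$. We treat two cases in parallel:
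\begin{align*}
\text{(U)}&\quad X_r=MTU(r),& X_\infty&=MU;\\
\text{(SO)}&\quad X_r=\Sigma MTSO(2r+1),& X_\infty&=MSO.
\end{align*}
In both cases $X_0=S^0$, and there are maps $\mu:X_r\to\Sigma^{-2r}X_\infty$. Put $X_{-1}=*$ and define $Y_r$ by the cofibre sequence
\begin{equation}\label{eq:cof}
\Sigma^{-2}X_{r-1}\to X_r\xrightarrow{\omega}Y_r\xrightarrow{\partial}\Sigma^{-1}X_{r-1}.
\end{equation}
We call $\partial$ the transfer. In case (U), $Y_r=\Sigma^\infty BU(r)_+$. In case (SO) and for $r\geq1$, $Y_r$ is a summand of $\Sigma^\infty BSO(2r)_+$ and
\begin{equation}\label{eq:split}
MTSO(2r)\simeq X_r\vee\Sigma^\infty BSO(2r+1)_+
\end{equation}
(Section~\ref{sec:spectra}). Thus $B\CC_{2r+1}\simeq\Omega^\infty X_r$. The spaces $B\CC_{2r}$ and $\Omega^\infty MTSO(2r)$ are products of $\Omega^\infty\Sigma X_r$ and $\Omega^\infty X_r$, respectively, with free infinite loop spaces, whose homology is known \cite{CLM}.

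\begin{thm}\label{thm:A}
For all $r,m\geq0$ the map
\[
(\omega,\mu)_*:H_*(\Omega_0^\infty\Sigma^mX_r)\to H_*(\Omega_0^\infty\Sigma^mY_r)\otimes H_*(\Omega_0^\infty\Sigma^{m-2r}X_\infty)
\]
is injective. In particular $H_*(\Omega_0^\infty\Sigma^mX_r)$ is a free commutative algebra, and it is primitively generated if $m$ is odd.
\end{thm}

The space $\Omega_0^\infty\Sigma X_r$ is the product of its universal cover $Z_r$ with a torus, whose fundamental group is $\pi_{2r}X_\infty$. We write $P$ for primitives and $Q$ for indecomposables.

\begin{thm}\label{thm:B}
The sequence of Hopf algebras
\[
H_*(\Omega^\infty\Sigma Y_{r+1})\xrightarrow{\partial_*}H_*(\Omega_0^\infty X_r)\xrightarrow{\mu_*}H_*(\Omega_0^\infty\Sigma^{-2r}X_\infty)
\]
is exact. The suspension $\sigma_*:QH_*(\Omega_0^\infty X_r)\to PH_*(Z_r)$ is surjective.
\end{thm}

It remains to count generators. The Poincar\'e series of $Y_j$ is $\Pi_j(t)=\prod_{i=1}^j(1-t^{2i})^{-1}$ in case (U) and $\Pi_j(t)=t^{2j}\prod_{i=1}^j(1-t^{4i})^{-1}$ in case (SO). With $\varepsilon_k$ the $k$th elementary symmetric function, put
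\begin{align*}
f^c_{k,j}(t)&=\sum_{s\geq k}\frac{t^{2cp^s}\,\varepsilon_k(t^{-2},t^{-2p},\dots,t^{-2p^{s-1}})\,\Pi_j(t^{p^s})}{\prod_{i=0}^{s-1}(1-t^{2p^s-2p^i})},\\
h^c_{k,r}(t)&=\sum_{q=0}^r(-1)^qf^c_{k+q,r-q}(t).
\end{align*}
Let $\Psi_r(t)$ be the sum of the terms of degree at least $2$ in
\[
\sum_{j=0}^rt^{2j-2r-1}h^1_{0,j}(t)+\sum_{c\geq1}\bigl(h^c_{2c-1,r}(t)+t^{-1}h^{c+1}_{2c,r}(t)\bigr),
\]
and let $\Psi_r^\ev$ be its even part.

\begin{thm}\label{thm:C}
The Poincar\'e series of $PH_*(Z_r)$ is $\Psi_r(t)$. The algebras $H_*(Z_r)$ and $H_*(\Omega^\infty_0X_r)$ are free commutative on graded sets with generating series
\[
\Psi_r(t)-\Psi_r^\ev(t^p)\quad\text{and}\quad t^{-1}\Psi_r(t)+t^{-2}\Psi_r^\ev(t^p),
\]
respectively.
\end{thm}

For example, take $p=3$. Then $H_*(\Omega_0^\infty MTSO(4))$ is the tensor product of $H_*(\Omega^\infty_0\Sigma^\infty BSO(5)_+)$ with a free commutative algebra whose generators are counted by $2t^4+2t^8+3t^{12}+t^{15}+4t^{16}+\cdots$.

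The starting point is the idea of \cite{G}. There the transfer is studied as a map of unstable Dyer--Lashof modules graded by the number of Bocksteins, and its image for $X_0=S^0$ is shown to be the part with at least one Bockstein. Our Theorem~\ref{thm:main} is the corresponding statement for every $X_r$. To prove it we assemble all the transfers into one complex. Its dual is a complex of invariant differential forms, indexed by the linearly independent subsets of an $\F_p$-vector space, and we prove it exact by commutative algebra over the Dickson invariants. Brown--Gitler spectra then take the place of the Eilenberg--Moore spectral sequence used in \cite{G}.

\subsection{Other sources of the method}

Complexes of transfers for the groups $O(d)$ were considered in \cite{KZ2}, in analogy with Kuhn's solution of the Whitehead conjecture. Derived functors of destabilisation were calculated by Lannes and Zarati \cite{LZ,Za}, and applied to the homology of infinite loop spaces by Kuhn and McCarty \cite{KM}. The complex of independent subsets, over $\F_2$, occurs in equivariant bordism \cite{CLT}. Lemma~\ref{lem:generic} is a form of the classical fact that matroid complexes are Cohen--Macaulay.

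\section{Recollections}

\subsection{Hopf algebras}

Our Hopf algebras are connected, of finite type, commutative and cocommutative. They form an abelian category. If one of them is free commutative or primitively generated, so is each Hopf subalgebra \cite{MM}.

The Dieudonn\'e functors $\DD_n$, $n\geq1$, take values in finite abelian $p$-groups, and are exact and jointly faithful \cite{Sch,Go}. There is a natural inclusion $P_nH\subseteq\DD_nH$, which is an equality if $n$ is odd or $H$ is primitively generated. For odd $n$ also $P_nH\cong Q_nH$. The length $\ell_n$ of $\DD_nH$ is the number of composition factors $E[x]$ or $\F_p[x]/(x^p)$ with $|x|=n$. Hence a free commutative $H$ has $\ell_n-\ell_{n/p}$ generators in each even degree $n$. For a spectrum $X$ we write $\DD_nX=\DD_nH_*(\Omega_0^\infty X)$.

\subsection{The spectral sequence}

Let $\mathscr A$ be the Steenrod algebra. Let $D$ be the left adjoint of the inclusion of unstable modules in $\mathscr A$-modules, let $D_s$ be its derived functors, and put
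\[
L_sM=D_s(\Sigma^{-s}M).
\]
The injective unstable module $J(n)$ represents the functor taking an unstable module $M$ to the dual of $M^n$.

\begin{thm}[\cite{GLM}; see also \cite{Go}]\label{thm:GLM}
For even $n>0$ there is a finite $p$-torsion spectrum $T(n)$ with $H^*T(n)\cong J(n)$, and a natural isomorphism $[T(n),X]\cong\DD_nX$.
\end{thm}

Let $X$ be bounded below and of finite type, and consider the Adams spectral sequence for maps from $T(n)$ to $X$. In stem $0$ it converges to $\DD_nX$, and
\begin{equation}\label{eq:ASS}
E_2^s=\operatorname{Ext}^s_{\mathscr A}(\Sigma^{-s}H^*X,J(n))\quad\text{is dual to}\quad(L_sH^*X)^n.
\end{equation}
Stem $-1$ for $X$ is stem $0$ for $\Sigma X$.

\subsection{The loop suspension}

\begin{prop}\label{prop:susp}
Let $Z$ be a simply connected infinite loop space of finite type.
\begin{enumerate}
\item[(a)] The map $\sigma_*:Q_nH_*(\Omega Z)\to P_{n+1}H_*(Z)$ is injective for odd $n$ and surjective for even $n$.
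\item[(b)] Suppose that $H_*(Z)$ is primitively generated and that $\sigma_*$ is surjective. If $\Psi$ is the Poincar\'e series of $PH_*(Z)$, then $H_*(\Omega Z)$ is free commutative with generating series $t^{-1}\Psi(t)+t^{-2}\Psi^\ev(t^p)$.
\end{enumerate}
\end{prop}

Part (a) is in \cite{Br,Cl}. Part (b) is the Kudo transgression argument which proves \cite[Corollary 1.5]{G}. The generators are a preimage $y$ of each element of a basis of primitives, together with $\beta Q^iy$ when $|y|=2i-1$.

\subsection{The spectra $X_r$ and $Y_r$}\label{sec:spectra}

Put $M_r=H^*X_r$ and $N_r=H^*Y_r$. The sequence \eqref{eq:cof} gives a short exact sequence
\begin{equation}\label{eq:ses}
0\to N_r\xrightarrow{i}M_r\xrightarrow{\rho}\Sigma^{-2}M_{r-1}\to0.
\end{equation}
In case (U), $N_r=\F_p[y_1,\dots,y_r]^{\Sigma_r}$ and $M_r=(y_1\cdots y_r)^{-1}N_r$, with the usual action on Laurent polynomials. The map $\rho$ takes the coefficient of $y_r^{-1}$. In case (SO), restriction to a maximal torus identifies \eqref{eq:ses} with the part of the unitary sequence in which all exponents are odd. Reduced powers change exponents by multiples of $p-1$, so this part is a direct summand.

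In case (SO), \eqref{eq:gmtw} gives a cofibre sequence $\Sigma^\infty BSO(2r+1)_+\to MTSO(2r)\to X_r$. The composite of its first map with the map to $\Sigma^\infty BSO(2r)_+$ is the Becker--Gottlieb transfer of the universal $S^{2r}$-bundle \cite{KZ1}. It is split injective because $\chi(S^{2r})=2$, and its cofibre is $Y_r$ by the octahedral axiom. This gives the splittings stated in the introduction.

Since the $Y_j$ are connective, $\pi_0\Sigma^mX_r=\pi_{2r-m}X_\infty$ for $m\geq0$, and this group is free. So $\Omega_0^\infty\Sigma^{m+1}X_r$ is the product of a torus and its universal cover.

Finally, $X_\infty$ is a wedge of even suspensions of $BP$. By \cite{Wi}, $H_*(\Omega_0^\infty\Sigma^tX_\infty)$ is polynomial on generators of even degree if $t$ is even, and exterior on generators of odd degree if $t$ is odd.

\section{Unstable modules and invariant forms}

\subsection{Bockstein degree}

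For an unstable module $U$, the module $\Phi U$ has an element $\Phi x$ of degree $2pj$ for each $x\in U^{2j}$, and one of degree $2pj+2$ for each $x\in U^{2j+1}$. The map $\lambda:\Phi U\to U$ sends these to $\mathscr P^jx$ and $\beta\mathscr P^jx$. For a free $\mathscr A$-module $C$ the sequence $0\to\Phi DC\to DC\to\Sigma D\Sigma^{-1}C\to0$ is exact \cite[\S1.7]{Sw}. Applying it to a resolution gives an exact sequence
\begin{equation}\label{eq:loop}
\Phi L_s\Sigma M\xrightarrow{\lambda}L_s\Sigma M\xrightarrow{\sigma}\Sigma L_sM\to\Phi L_{s-1}M\xrightarrow{\lambda}L_{s-1}M.
\end{equation}
The map $\sigma$ commutes with connecting homomorphisms, and is an isomorphism in odd degrees.

The algebra $\mathscr A$ has a second grading, the \emph{Cartan degree}, which counts Bocksteins. Let $M$ be bounded below and concentrated in degrees of one parity, and place it in Cartan degree $0$. Then $L_sM$ inherits a Cartan degree. We write $L^k_sM$ for its part of Cartan degree $s-k$, put $L^k=\bigoplus_sL^k_s$, and call $k$ the \emph{Bockstein degree}. The degrees in $L^kM$ have the parity of those in $\Sigma^kM$. The sequence \eqref{eq:loop} preserves Cartan degree if $\Phi x$ is given that of $\lambda\Phi x$.

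\begin{lem}\label{lem:range}
We have $L^kM=0$ for $k<0$. If $M$ is a suspension or desuspension of $H^*X_\infty$, then $L^kM=0$ for $k\neq0$.
\end{lem}

\begin{proof}
The first claim is clear for $s=0$, and we use induction on $s$. In \eqref{eq:loop}, $\Sigma L^k_sM$ maps to $\Phi L^{k-1}_{s-1}M\oplus\Phi L^k_{s-1}M$, which is zero for $k<0$. So $L^k_s\Sigma^qM\to\Sigma^qL^k_sM$ is onto for all $q$. If a module is concentrated in degrees $\geq b>0$, then $D$ does not change its minimal resolution in degrees $\leq pb$. Hence $L_s\Sigma^qM$ vanishes in degree $n+q$ when $s\geq1$, $n$ is fixed and $q$ is large. The first claim follows.

The module $H^*X_\infty$ is a sum of suspensions of $\mathscr A\otimes_{\mathscr E}\F_p$, where $\mathscr E$ is exterior on the Milnor primitives. These have Cartan degree $1$, so the $s$th term of the Koszul resolution lies in Cartan degrees $\geq s$. This excludes $k>0$.
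\end{proof}

For $M$ concentrated in even degrees put
\[
F^c_kM=L^k(\Sigma^{2c-k}M).
\]
It lies in even degrees, and $\sigma$ identifies $L^k(\Sigma^{2c-k+1}M)$ with $\Sigma F^c_kM$. Write $\xi x=\mathscr P^{|x|/2}x$. Then \eqref{eq:loop} becomes a long exact sequence
\begin{equation}\label{eq:EHP}
F^{c+1}_k\xrightarrow{\sigma}\Sigma^2F^c_k\to\Phi F^c_{k-1}\oplus\Phi\Sigma F^c_k\xrightarrow{(\xi,\beta\xi)}F^c_{k-1}\xrightarrow{\sigma}\Sigma^2F^{c-1}_{k-1}.
\end{equation}
The second map lowers $s$ by one and the others preserve $s$. The two middle summands lie in degrees congruent to $0$ and $2$ modulo $2p$, respectively.

\subsection{Invariant forms}

For an $s$-dimensional vector space $W$ let $\Omega(W)=\Lambda(dW)\otimes\F_p[W]$. This is the cohomology of $B(W^*)$, with $|w|=2$, $|dw|=1$ and $\beta(dw)=w$. Put
\[
f_W(x)=\prod_{w\in W}(x+w)=\sum_{i=0}^sq_ix^{p^i},\qquad e=e_W=q_0=\prod_{0\neq w\in W}w.
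\]
By Dickson's theorem, $\F_p[W]^{GL(W)}=\F_p[q_0,\dots,q_{s-1}]$. For a basis $(w_h)$ of $W$, the Moore determinant $\Delta_W=\det(w_h^{p^i})$ is a product of nonzero elements of $W$, and $\Delta_W^{p-1}=\pm e$. So there are unique $1$-forms $\theta_i=\theta_i^W$, with $e$ inverted, such that
\begin{equation}\label{eq:theta}
dw=\sum_{i=0}^{s-1}w^{p^i}\theta_i\qquad\text{for all }w\in W.
\end{equation}
They are $GL(W)$-invariant, and $|\theta_i|=1-2p^i$. M\`ui's theorem \cite{Mui} says that for $k\geq1$ the invariant $k$-forms in $\Omega(W)$ are $e\,\Lambda^k(\theta)\,\F_p[q_0,\dots,q_{s-1}]$.

Let $\hat H$ be the span of $H^*B\Z/p=\Lambda(dv)\otimes\F_p[v]$ and $v^{-1}dv$. It is an extension of $\Sigma^{-1}\F_p$ by $H^*B\Z/p$. Tensoring with $M$ gives a connecting homomorphism $L_sM\to L_{s-1}(H^*B\Z/p\otimes M)$. For unstable $M$, iteration gives an $\mathscr A$-linear map
\[
\alpha:L_sM\to\Omega(W)\otimes M,\qquad W=\langle v_1,\dots,v_s\rangle,
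\]
where the first step introduces $v_s$. It commutes with $\sigma$. It takes $L^k_s$ to $k$-forms, as one sees by giving $v^idv$ Cartan degree $0$ and $v^i$ Cartan degree $1$.

Zarati proved that $\alpha$ maps $L_s\Sigma M$ isomorphically onto $\Sigma R_sM$ for unstable $M$, where $R_s$ is the Singer functor \cite{Za}; see also \cite{Po}. We write this out for $M=\Sigma^mN$. Let $\St_s:N\to\F_p[W]\otimes N$ be the total $s$-fold reduced power, which multiplies degrees by $p^s$.

\begin{thm}[\cite{Za}]\label{thm:Za}
Let $N$ be unstable and concentrated in even degrees, and let $m\geq0$. Then $\alpha$ maps $L^k_s(\Sigma^{m+1}N)$ isomorphically onto
\[
\Sigma^{m+1}\,e^{\lceil(m+k)/2\rceil}\,\Lambda^k(\theta)\,\F_p[q_0,\dots,q_{s-1}]\,\St_s(N).
\]
This is a free $\F_p[q_0,\dots,q_{s-1}]$-module on the evident generators.
\end{thm}

For $c\geq1$, and for $c=k=0$, put
\[
K^c_k(N)=\bigoplus_{s\geq k}\Sigma^{2c-k}e^c\Lambda^k(\theta)\,\F_p[q_0,\dots,q_{s-1}]\,\St_s(N).
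\]
Then $\alpha$ identifies $F^c_kN$ with $K^c_k(N)$ whenever $2c\geq k$. The Poincar\'e series of $K^c_k(N_j)$ is $f^c_{k,j}$; for $c=0$ we ignore the infinite constant term.\subsection{The transfer}\label{sec:transfer}

From \eqref{eq:ses} we get a long exact sequence
\begin{equation}\label{eq:les}
F^c_{k+1}M_{r-1}\xrightarrow{\partial}F^c_kN_r\xrightarrow{i}F^c_kM_r\xrightarrow{\rho}F^{c-1}_kM_{r-1}\xrightarrow{\partial}F^{c-1}_{k-1}N_r.
\end{equation}
We describe the differential $\partial i$ in case (U).

Let $V$ be a finite dimensional $\F_p$-vector space, $G=GL(V)$ and $R=\F_p[V^*]$. For a linearly independent subset $S\subset V$, let $G_S$ be its setwise stabiliser and $W=S^\perp\subseteq V^*$ its annihilator. Write $e_S$ and $\theta^S$ for $e_W$ and $\theta^W$. If $y_1,\dots,y_j\in V^*$ are dual to $S$, then
\[
R^{G_S}=\F_p[q_0,\dots,q_{s-1}]\otimes\F_p[f_W(y_1),\dots,f_W(y_j)]^{\Sigma_j},\qquad s=\dim W.
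\]
This is a polynomial ring, and its second factor is $\St_s(N_j)$. The group $G$ is transitive on the independent sets of each size. Hence
\[
K^c_k=K^c_k(V)=\Bigl(\bigoplus_Se_S^c\,\Lambda^k(\theta^S)\,R\Bigr)^G
\]
is, up to suspension, the sum of the parts of the $K^c_k(N_j)$ with $s+j=\dim V$. By M\`ui's theorem,
\begin{equation}\label{eq:Mui}
K^c_k=\Bigl(\bigoplus_Se_S^{c-1}\,\Lambda^k(dS^\perp)\otimes R\Bigr)^G\qquad\text{for }k,c\geq1.
\end{equation}
Let $\iota_v$ be contraction with $v\in V$, and define
\[
(\delta g)_S=\sum_{v\in S}\iota_v\,g_{S\setminus v}.
\]
Contractions anticommute, so $\delta^2=0$. For $c\geq1$, $\delta$ maps $K^c_k$ to $K^c_{k-1}$. For $k\geq2$ this follows from \eqref{eq:Mui}. For $k=1$, write $W'=(S\setminus v)^\perp=W\oplus\langle y\rangle$ with $y(v)=1$. Then \eqref{eq:theta} gives $\iota_v\theta_i^{W'}=q_i/f_W(y)$, while $e_{W'}=-e_Wf_W(y)^{p-1}$, and the claim follows.

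Let $\xi$ also denote the ring endomorphism of $\Omega(V^*)$ with $\xi w=w^p$ and $\xi\,dw=dw$. It commutes with $\delta$ and preserves $K^1$. The Bockstein anticommutes with $\delta$, and $\beta\xi K^1_{k+1}\subseteq K^1_k$. For $k\geq1$ this follows from \eqref{eq:Mui}. For $k=0$ it follows from $\beta\xi\theta_i=-q_{i+1}/e$, obtained by applying $\beta\xi$ to \eqref{eq:theta} and using $f_W(w)=0$.

\begin{lem}\label{lem:delta}
For $2c\geq k\geq1$, the map $\partial i:F^c_kN_{j-1}\to F^c_{k-1}N_j$ corresponds under $\alpha$ to $\pm\delta$.
\end{lem}

\begin{proof}
Define an $\mathscr A$-linear map $\tr:\hat H\otimes N_{j-1}\to\Sigma M_j$ by
\[
\tr(v^n\otimes\phi)=0,\qquad\tr(v^ndv\otimes\phi)=\sum_{a=1}^jy_a^n\,\phi(y_1,\dots,\hat y_a,\dots,y_j).
\]
It takes $H^*B\Z/p\otimes N_{j-1}$ into $\Sigma N_j$, and on quotients it induces $\Sigma^{-1}i$. By naturality of connecting homomorphisms, $\alpha\partial i=\pm(1\otimes\tr)\alpha$. The map $1\otimes\tr$ contracts in the last variable, substitutes $y_a$ for that variable, and sums over $a$. This is $\delta$.
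\end{proof}

In an invariant form, the terms containing $dv_s$ have $v_s$-exponent congruent to $-1$ modulo $p-1$, hence odd. So $\delta$ commutes with the projections of Section~\ref{sec:spectra}. The complex in case (SO) is therefore a direct summand of the complex in case (U).

\begin{lem}\label{lem:czero}
The map $\sigma:F^1_kN_j\to\Sigma^2F^0_kN_j$ is the inclusion $K^1_0\subseteq K^0_0$ for $k=0$, and an isomorphism for $k=1$. Under the resulting identification of $F^0_1N_j$ with $K^1_1(N_j)$, the operations $\xi$ and $\beta\xi$ are those defined on forms, and both are injective.
\end{lem}

\begin{proof}
We have $\Sigma F^0_1N_j=L^1N_j$, on which $\alpha$ is defined. As $\alpha$ commutes with $\sigma$, Theorem~\ref{thm:Za} gives the case $k=0$ and injectivity for $k=1$. On $1$-forms the two Steenrod operations are
\[
\textstyle\sum g_h\,dv_h\mapsto\sum g_h^p\,dv_h\quad\text{and}\quad\sum g_h\,dv_h\mapsto\sum g_h^pv_h,
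\]
and both are injective. So is $\xi$ on $K^0_0$. Surjectivity of $\sigma$ for $k=1$ now follows from \eqref{eq:EHP} by induction on $s$.
\end{proof}

\section{Homological algebra of the transfer}

\subsection{Exactness of the complex of forms}

We keep the notation of Section~\ref{sec:transfer}.

\begin{thm}\label{thm:exact}
\begin{enumerate}
\item[(a)] $H_k(K^c)=0$ for all $k,c\geq1$.
\item[(b)] If $g\in K^0_0$ and $\xi g\in\delta K^1_1$, then $g\in\delta K^1_1$.
\item[(c)] If $g\in K^1_1$ and $\beta\xi g\in\delta K^1_1$, then $g\in\delta K^1_2$.
\end{enumerate}
\end{thm}

The proof compares $K^c$ locally with a simpler complex. Let $\mathscr U$ be a finite family of vectors spanning a vector space; repetitions and zeros are allowed. Put $I_k(\mathscr U)=\bigoplus_S\Lambda^k(S^\perp)$, summed over the independent subfamilies $S$, with $\delta$ defined as before.

\begin{lem}\label{lem:generic}
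$H_k(I(\mathscr U))=0$ for $k\geq1$.
\end{lem}

\begin{proof}
Zero vectors can be discarded. If $\mathscr U$ is a basis, $I(\mathscr U)$ is a tensor product of complexes for a single vector, and each of these has homology only in degree $0$. Otherwise choose $v$ such that $\mathscr U\setminus v$ still spans. The sets containing $v$ form a subcomplex, isomorphic to the complex of the image of $\mathscr U\setminus v$ modulo $v$. The quotient is $I(\mathscr U\setminus v)$. Now use induction.
\end{proof}

Extend scalars to an algebraic closure $\F$ of $\F_p$, and let $\mathscr O=\F\otimes\xi(R^G)$. This is a polynomial ring. Each $R^{G_S}$ is a polynomial ring finite over $\xi(R^G)$, so $K^c$ and $\xi K^1$ become bounded complexes of finitely generated free $\mathscr O$-modules. The closed points of $\operatorname{Spec}\mathscr O$ are the $G$-orbits in $V\otimes\F$. For $z\in V\otimes\F$, let $U\subseteq V$ be the smallest subspace with $z\in U\otimes\F$, and let $\gamma(z)$ be its codimension. Write $C(z)$ for the fibre of a complex $C$ at the orbit of $z$.

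\begin{lem}\label{lem:acyclic}
Let $C$ be a bounded complex of finitely generated free $\mathscr O$-modules in degrees $\geq0$. If $H_k(C(z))=0$ for all $z$ and all $k>\gamma(z)$, then $H_kC=0$ for $k\geq1$.
\end{lem}

\begin{proof}
Otherwise let $\mathfrak p$ be a minimal prime in the support of $\bigoplus_{k\geq1}H_kC$, and let $h$ be its height. The points with $\gamma>h$ form a closed set of codimension greater than $h$. So $\mathfrak p$ is contained in the maximal ideal of some $z$ with $\gamma(z)\leq h$. Locally at $z$, and hence at $\mathfrak p$, $C$ is homotopy equivalent to a free complex in degrees $0,\dots,h$. Its homology in positive degrees has finite length over $\mathscr O_{\mathfrak p}$, a ring of depth $h$. The acyclicity lemma of Peskine and Szpiro \cite{PS} says that this homology is zero, a contradiction.
\end{proof}

\begin{lem}\label{lem:local}
Let $\gamma=\gamma(z)$ and $c\geq1$. The complexes $K^c(z)$ and $(\xi K^1)(z)$ have no homology in degrees above $\gamma$. The map $H_\gamma((\xi K^1)(z))\to H_\gamma(K^1(z))$ is injective.
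\end{lem}

\begin{proof}
The stabiliser of $z$ is the group $G_z$ fixing $U$ pointwise, and $w\in V^*$ vanishes at $z$ exactly when $w\in U^\perp$. Let $\hat R$ be the completion of $\F\otimes R$ at $z$. Completion is flat and so commutes with invariants. Hence the completion of $K^c$ at the orbit of $z$ is
\[
\hat K^c_k=\Bigl(\bigoplus_Se_S^c\,\Lambda^k(\theta^S)\,\hat R\Bigr)^{G_z}.
\]
Given $S$, put
\[
S'=S\setminus U,\qquad W=S^\perp,\qquad W_0=(S'\cup U)^\perp=W\cap U^\perp.
\]
The stabiliser $H$ of $S$ in $G_z$ is the stabiliser of $S'$. It preserves $W_0$ and acts trivially on $S'^\perp/W_0$. The quotient $e_W/e_{W_0}$ is a unit of $\hat R^H$. Let $s=\dim W$ and $s_0=\dim W_0$, and for $w\in S'^\perp$ put
\[
\tau(w)=dw-\sum_{i<s_0}w^{p^i}\theta_i^{W_0}.
\]
This is linear in $w$ and zero on $W_0$, so it is $H$-invariant.

\emph{Claim.} Over $\hat R^H$, the forms $\theta^W_i$ span the same module as the $\theta_i^{W_0}$ together with $\tau(W)$.

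Indeed, the additive polynomials $x^{p^i}$ ($i<s_0$) and $f_{W_0}(x)^{p^l}$ ($l<s-s_0$) are obtained from $x,x^p,\dots,x^{p^{s-1}}$ by a unitriangular matrix with $H$-invariant entries. So the span of the $\theta_i^W$ has a basis $\theta_i'$, $\theta_l''$ with
\[
dw=\sum_iw^{p^i}\theta_i'+\sum_lf_{W_0}(w)^{p^l}\theta_l''\qquad(w\in W).
\]
Taking $w\in W_0$ gives $\theta_i'=\theta_i^{W_0}$, and therefore $\tau(w)=\sum_lf_{W_0}(w)^{p^l}\theta_l''$. For a basis $(w_h)$ of $W/W_0$, the matrix $(f_{W_0}(w_h)^{p^l})$ is $H$-invariant. Its determinant is a product of elements of $W\setminus W_0$, hence a unit. This proves the claim.

Let $I(S')$ be the complex of Lemma~\ref{lem:generic} for the images of all vectors of $U$ in $\langle S',U\rangle/\langle S'\rangle$. The dual of this space is $S'^\perp/W_0$. By the claim, $\tau$ gives a decomposition of modules
\begin{equation}\label{eq:decomp}
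\hat K^c_k=\bigoplus_{S'}\ \bigoplus_{k_0+k_1=k}\bigl(e_{W_0}^c\Lambda^{k_0}(\theta^{W_0})\hat R^H\bigr)\otimes I_{k_1}(S'),
\end{equation}
where $S'$ runs over representatives of the $G_z$-orbits. For $v\in U$ we have $\iota_v\theta_i^{W_0}=0$ and $\iota_v\tau(w)=w(v)$. So the part of $\delta$ that preserves $|S'|$ is, up to sign, the differential of $I(S')$. The rest of $\delta$ increases $|S'|$.

Now pass to the fibre and filter by $|S'|$. By Lemma~\ref{lem:generic}, the associated graded complex has homology only where $k_1=0$, and there $k=k_0\leq s_0\leq\gamma$. This proves the vanishing for $K^c$. The same argument, with $\xi$ applied throughout, proves it for $\xi K^1$.

The equality $k_0=\gamma$ forces $S'=\emptyset$. So for both $K^1$ and $\xi K^1$, the group $H_\gamma$ of the fibre injects into that of the quotient complex $S'=\emptyset$, where it is carried by the summand $k_0=\gamma$. Here $W_0=U^\perp$. Let $\eta$ be a generator of $\Lambda^\gamma(dW_0)$, and put $\Delta=\Delta_{W_0}$ and $e=e_{W_0}$. Then $e\,\theta_0\cdots\theta_{\gamma-1}$ is a nonzero scalar multiple of $\Delta^{p-2}\eta$, and $\eta\,\tau(w)=\eta\,dw$. The two summands are therefore the completions of
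\[
\Delta^{p(p-2)}\eta\,\xi(R^{G_z})\otimes I(\emptyset)\quad\text{and}\quad\Delta^{p-2}\eta\,R^{G_z}\otimes I(\emptyset).
\]
The map between them is induced by the inclusion of $e^{p-2}\xi(R^{G_z})$ in $R^{G_z}$. If $\gamma>0$, then $R^{G_z}$ is a polynomial ring with $e$ among its generators: the generators are the Dickson invariants of $W_0$ and the values of $f_{W_0}$ on a basis of $V^*/W_0$. If $\gamma=0$, then $e=1$ and $R^{G_z}=R$. In both cases the inclusion splits over $\xi(R^{G_z})$, so it is injective on fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Part (a) follows from Lemmas~\ref{lem:acyclic} and~\ref{lem:local}.

For the other parts, consider a chain map $C'\to C$ of complexes satisfying the hypothesis of Lemma~\ref{lem:acyclic}, which is injective on $H_{\gamma(z)}$ of each fibre. Its mapping cone also satisfies the hypothesis, so $H_0C'\to H_0C$ is injective.

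In (b), $\xi g\in K^1_0$ implies $g\in K^1_0$, since $e_S$ is a prime or a unit in $R^{G_S}$. Now apply the preceding remark to $\xi K^1\to K^1$.

For (c), apply it to $\beta:C'\to K^1$, where $C'_k=\xi K^1_{k+1}$ for $k\geq0$. If $\gamma(z)\geq1$, then $H_k(C'(z))=0$ for $k\geq\gamma(z)$ and there is nothing to check. If $\gamma(z)=0$, let $I$ be the complex of the family of all vectors in $V$. By \eqref{eq:decomp}, $(\xi K^1)(z)=I\otimes\F$ and $K^1(z)=I\otimes R(z)$. Here $R(z)$ is the quotient of $\F\otimes R$ by the elements $(w-w(z))^p$, and it contains $V^*\otimes\F$. So we must show that
\[
I_1/\delta I_2\to H_0(I)\otimes V^*,\qquad g\mapsto\sum_S[S]\otimes g_S,
\]
is injective.

Suppose that $g$ maps to zero. Let $S$ be a nonempty independent set, and put $v_0=-\sum_{v\in S}v$. Let $\zeta$ be the functional on $I_0$ that adds the coefficients of the subsets of $S\cup\{v_0\}$ with $|S|-1$ elements. The vectors of $S\cup\{v_0\}$ have sum zero, so $\zeta\delta=0$. Now evaluate $\zeta\otimes v_0$ on the image of $g$. Subsets containing $v_0$ contribute nothing, and we get
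\[
0=\sum_{v\in S}g_{S\setminus v}(v_0)=-\sum_{v\in S}g_{S\setminus v}(v)=-(\delta g)_S.
\]
Thus $\delta g=0$, and $g\in\delta I_2$ by Lemma~\ref{lem:generic}.
\end{proof}

\subsection{The main technical theorem}

\begin{thm}\label{thm:main}
Let $k\geq1$, and suppose that $2c\geq k$ or $(k,c)=(1,0)$. Then for all $r\geq0$ the map $i:F^c_kN_r\to F^c_kM_r$ is surjective, and $\partial:F^c_kM_r\to F^c_{k-1}N_{r+1}$ is injective. Furthermore
\[
(\xi,\beta\xi):\Phi F^0_0M_r\oplus\Phi\Sigma F^0_1M_r\to F^0_0M_r
\]
is injective.
\end{thm}

\begin{proof}
Case (SO) is a summand of case (U), so we assume the latter. By \eqref{eq:les}, $\partial$ is injective for $(c,r)$ exactly when $i$ is surjective for $(c+1,r+1)$. So for the first statement it is enough to consider $i$.

If $k\geq2$, and either $2c\geq k$ or $(k,c)=(2,0)$, then
\begin{equation}\label{eq:three}
F^c_kN_{r-1}\xrightarrow{\partial i}F^c_{k-1}N_r\xrightarrow{\partial i}F^c_{k-2}N_{r+1}
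\end{equation}
is exact. For $2c\geq k$ this is Theorem~\ref{thm:exact}(a) with Lemma~\ref{lem:delta}. The case $(2,0)$ follows from the case $(2,1)$ by Lemma~\ref{lem:czero}, since $\sigma$ commutes with $\partial i$. As $i\partial=0$, we deduce that
\begin{equation}\label{eq:meet}
\operatorname{Im}(i)\cap\operatorname{Ker}(\partial)=0\quad\text{in }F^c_1M_r,\qquad c\geq0.
\end{equation}

\emph{Claim 1.} The map $i$ is surjective for each pair $(k,c)$ allowed in \eqref{eq:three}.

Let $y\in F^c_kM_r$. Then $\partial y$ is killed by $\partial i$, so $\partial y=\partial ix$ for some $x$. Hence $y-ix$ is in the image of $\rho$. Repeating the argument and using $\rho i=0$, we find that $y-ix$ is in the image of $F^{c+q}_kM_{r+q}=F^c_k(\Sigma^{2q}M_{r+q})$ for every $q$. In a fixed degree, for fixed $s$ and large $q$, this group is $F^c_k(\Sigma^{-2r}H^*MU)$. That is zero by Lemma~\ref{lem:range}, so $y=ix$.

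\emph{Claim 2.} The operation $\xi$ is injective on $F^0_1M_r$.

By \eqref{eq:EHP}, its kernel is a natural quotient of $F^0_2M_r$. By Claim 1 it is therefore a quotient of the kernel of $\xi$ on $F^0_1N_r$, which is zero by Lemma~\ref{lem:czero}.

\emph{Claim 3.} The map $i:F^c_1N_r\to F^c_1M_r$ is surjective for all $c\geq0$.

We use induction on $r$, starting from $M_0=N_0$. By \eqref{eq:meet} and the hypothesis for $r-1$, the map $\partial$ is injective on $F^c_1M_{r-1}$ for $c\geq0$. This gives the claim for $r$ when $c\geq1$. The hypothesis also shows that the kernel of $i:F^0_0N_r\to F^0_0M_r$ is contained in $\delta K^1_1$.

For $c=0$ we use a second induction, on the homological degree $s$. There is nothing to prove for $s=0$. First we show that $\beta\xi$ is injective on $F^0_1M_r$ in homological degree $s-1$. An element of its kernel is of the form $ix$, and then $\beta\xi x\in\delta K^1_1$. By Theorem~\ref{thm:exact}(c), $x\in\delta K^1_2$, so $ix=0$.

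It now follows from \eqref{eq:EHP} that in homological degree $s$, every element of $F^0_1M_r$ of degree divisible by $2p$ comes from $F^1_1M_r$ under $\sigma$. Such an element is in the image of $i$, by the case $c=1$. So for any $y\in F^0_1M_r$ of homological degree $s$ we can write $\xi y=ix$. Then $\xi\partial y=\partial ix$ lies in $\delta K^1_1$. By Theorem~\ref{thm:exact}(b), $\partial y=\partial ix'$ for some $x'$. The element $\xi(y-ix')$ lies in the image of $i$ and in the kernel of $\partial$, so it vanishes by \eqref{eq:meet}. By Claim 2, $y=ix'$.

Claims 1 and 3 prove the first statement. By Claim 3 and Lemma~\ref{lem:czero}, $\sigma:F^1_1M_r\to\Sigma^2F^0_1M_r$ is surjective. The last statement follows from this and \eqref{eq:EHP}.
\end{proof}

Theorem~\ref{thm:main} identifies $F^c_kM_r$ with $\delta K^c_k(N_r)$ when $2c\geq k\geq1$. By Theorem~\ref{thm:exact}(a) and Lemma~\ref{lem:czero}, the Poincar\'e series are then
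\begin{equation}\label{eq:series}
h^c_{k,r}(t)\ \text{ for }F^c_kM_r\ (2c\geq k\geq1),\qquad t^{-2}h^1_{1,r}(t)\ \text{ for }F^0_1M_r.
\end{equation}

\section{Homology of $\Omega^\infty\Sigma^mX_r$}

\subsection{Collapse of the spectral sequence}

\begin{lem}\label{lem:targets}
Let $n>0$ be even and $m\geq0$. For $X=\Sigma^mY_r$ and $X=\Sigma^{m-2r}X_\infty$, no differential hits stem $0$ of the spectral sequence \eqref{eq:ASS}.
\end{lem}

\begin{proof}
For $X_\infty$, Lemma~\ref{lem:range} shows that the spectral sequence is concentrated in stems of one parity.

The spectrum $Y_r$ is a summand of $\Sigma^\infty Z_+$ for a connected space $Z$ with homology in even degrees. So we may take $X=\Sigma^{m}\Sigma^\infty Z_+$. By \cite[\S I.4]{CLM}, the length of $\DD_nX$ is the number of admissible monomials
\[
\beta^{\epsilon_1}Q^{i_1}\cdots\beta^{\epsilon_s}Q^{i_s}x
\]
of degree $n$ and excess at least $|x|$, where $x$ runs through a basis of $H_*X$. Put $k=\sum\epsilon_l$, $a_l=pi_{l+1}-\epsilon_{l+1}-i_l$ for $1\leq l<s$, and $a_0=i_s-\sum_{l\geq1}a_l$. The conditions become $a_l\geq0$ for $l\geq1$ and $2a_0\geq|x|+k$. The degree becomes
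\[
|x|+\sum_{l=0}^{s-1}\bigl(a_l|q_l|+\epsilon_{l+1}|\theta_l|\bigr).
\]
By Theorem~\ref{thm:Za}, the number of these monomials is the total dimension of $E_2$ in stem $0$. So by Theorem~\ref{thm:GLM} all of that stem survives.
\end{proof}

\begin{prop}\label{prop:collapse}
Let $n>0$ be even and $m\geq0$. Then $(\omega,\mu)$ is injective on $\DD_n\Sigma^mX_r$. The length of this group is the dimension in degree $n$ of $\bigoplus_{2c-k=m}F^c_kM_r$.
\end{prop}

\begin{proof}
In stem $0$, the $E_2$-term is dual to the degree $n$ part of the displayed sum, and only $k\geq0$ occurs. For $k\geq1$, the map $\omega^*=i$ is surjective by Theorem~\ref{thm:main}. For $k=0$, the surjection $\Sigma^{-2r}H^*X_\infty\to M_r$ induces a surjection, since $F_{-1}=0$. Thus $(\omega,\mu)$ is injective on $E_2$ in stem $0$.

By Lemma~\ref{lem:targets} and induction on the page, it remains injective and no differential hits stem $0$. The same statement for $m+1$ shows that no differential leaves stem $0$. So $E_2=E_\infty$ there, and both assertions follow.
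\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We must show that $(\omega,\mu)$ is injective on $\DD_n$ for all $n$. For even $n$ this is Proposition~\ref{prop:collapse}. For odd $n$, Proposition~\ref{prop:susp}(a) shows that the natural map
\begin{equation}\label{eq:odd}
\sigma_*:\DD_n\Sigma^mX_r\to\DD_{n+1}\Sigma^{m+1}X_r
\end{equation}
is injective, and this reduces us to the even case. The target of $(\omega,\mu)_*$ is free commutative, and primitively generated for odd $m$. These properties pass to Hopf subalgebras.
\end{proof}

\subsection{The image of the transfer}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Clearly $\mu\partial=0$. For even $n$ and $m\geq0$, Theorem~\ref{thm:GLM} gives an exact sequence
\[
\DD_n\Sigma^{m+1}Y_{r+1}\xrightarrow{\partial_*}\DD_n\Sigma^mX_r\to\DD_n\Sigma^{m+2}X_{r+1}.
\]
If $\mu_*x=0$, the image of $x$ in the third group is killed by $\mu_*$ and by $\omega_*$. It is then zero by Theorem~\ref{thm:A}, so $x$ is in the image of $\partial_*$. For $m=0$ this is the required exactness in even degrees.

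For $m=1$ the target of $\mu_*$ is zero, so $\partial_*:\DD_n\Sigma^2Y_{r+1}\to\DD_n\Sigma X_r$ is surjective. Its source is the space of primitives. This is spanned by Dyer--Lashof operations on suspension classes, so it is the image of $\DD_{n-1}\Sigma Y_{r+1}$ under $\sigma_*$. Hence the composite
\[
\DD_{n-1}\Sigma Y_{r+1}\xrightarrow{\partial_*}\DD_{n-1}X_r\xrightarrow{\sigma_*}\DD_n\Sigma X_r
\]
is surjective. The second map is injective by \eqref{eq:odd}, so both maps are surjective. This gives exactness in odd degrees, and shows that $\sigma_*$ hits all primitives of even degree. It hits those of odd degree by Proposition~\ref{prop:susp}(a).
\end{proof}

\section{The generators}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
All equations between series in this proof are asserted in positive degrees only. We first record the identity
\begin{equation}\label{eq:identity}
f^c_{k,j}(t)-f^c_{k,j}(t^p)=t^{-2}\bigl(f^{c+1}_{k,j}(t)+f^c_{k-1,j}(t^p)\bigr),
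\end{equation}
valid for $c\geq1$ and for $c=k=0$, with $f^c_{-1,j}=0$. To verify it, note that forming $f^c_{k,j}-t^{-2}f^{c+1}_{k,j}$ cancels the factor $1-t^{2p^s-2}$ in the $s$th term, and then expand $\varepsilon_k$ in its first variable. For $k,c\geq1$ the same identity follows for $h$.

Let $A_r$, $B_r$ and $C_r$ be the Poincar\'e series of $F^0_0M_r$, $F^0_1M_r$ and $F^{-1}_0M_r$. By \eqref{eq:les}, \eqref{eq:EHP}, Lemma~\ref{lem:range} and Theorem~\ref{thm:main}, there are exact sequences
\begin{gather*}
0\to F^0_1M_{r-1}\to F^0_0N_r\to F^0_0M_r\to F^{-1}_0M_{r-1}\to0,\\
0\to\Phi F^0_0M_r\oplus\Phi\Sigma F^0_1M_r\to F^0_0M_r\to\Sigma^2F^{-1}_0M_r\to\Phi\Sigma F^{-1}_0M_r\to0.
\end{gather*}
The first sequence and Proposition~\ref{prop:collapse} show that the three series have finite coefficients in positive degrees. Put $a_r(t)=A_r(t)-A_r(t^p)$. The two sequences give
\begin{align*}
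A_r(t)&=f^0_{0,r}(t)-B_{r-1}(t)+C_{r-1}(t),\\
C_r(t)-C_r(t^p)&=t^{-2}a_r(t)-B_r(t^p).
\end{align*}
Combine these, using \eqref{eq:identity} and $B_{r-1}=t^{-2}h^1_{1,r-1}$ from \eqref{eq:series}. The terms $B_{r-1}(t^p)$ cancel, and we get $a_r=t^{-2}(h^1_{0,r}+a_{r-1})$, with $a_{-1}=0$. Therefore
\[
a_r(t)=\sum_{j=0}^rt^{2j-2r-2}h^1_{0,j}(t).
\]

By Proposition~\ref{prop:collapse} and \eqref{eq:series}, the lengths of the groups $\DD_nX_r$ for even $n$ have generating series $A_r+\sum_{c\geq1}h^c_{2c,r}$. The algebra $H_*(\Omega_0^\infty X_r)$ is free commutative. So by \eqref{eq:identity} its generators of even degree are counted by
\begin{equation}\label{eq:evengens}
a_r(t)+t^{-2}\sum_{c\geq1}\bigl(h^{c+1}_{2c,r}(t)+h^c_{2c-1,r}(t^p)\bigr).
\end{equation}

Let $\Psi=\Psi^\ev+\Psi^{\mathrm{odd}}$ be the Poincar\'e series of $PH_*(Z_r)$. As $H_*(Z_r)$ is primitively generated, Proposition~\ref{prop:collapse} with $m=1$ gives
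\[
\Psi^\ev=\sum_{c\geq1}h^c_{2c-1,r}.
\]
By Theorem~\ref{thm:B} and Proposition~\ref{prop:susp}(b), the series \eqref{eq:evengens} equals $t^{-1}\Psi^{\mathrm{odd}}(t)+t^{-2}\Psi^\ev(t^p)$. Hence, in degrees at least $2$,
\[
\Psi^{\mathrm{odd}}=t\,a_r+t^{-1}\sum_{c\geq1}h^{c+1}_{2c,r},
\]
and so $\Psi=\Psi_r$. The generators of $H_*(\Omega^\infty_0X_r)$ are now given by Proposition~\ref{prop:susp}(b). Finally, $H_*(Z_r)$ is free commutative and primitively generated. Its generators are thus the primitives modulo the $p$th powers of primitives of even degree, and they are counted by $\Psi_r(t)-\Psi_r^\ev(t^p)$.
\end{proof}

\end{document}
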